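\documentclass{amsart}
\usepackage{amssymb}
\usepackage{mathpazo}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}

\title{Dynamical simplices on manifolds and minimal diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

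\begin{document}

\begin{abstract}
Let $M$ be a closed connected manifold of dimension at least $2$ carrying a circle action without fixed points. We determine which sets of probability measures on $M$ occur as the set of all invariant measures of a minimal homeomorphism, and show that this homeomorphism can be chosen topologically conjugate to a volume-preserving $C^\infty$ diffeomorphism. We also show that every metrizable Choquet simplex is the simplex of invariant measures of a minimal, area-preserving, real-analytic diffeomorphism of the $2$-torus. The characterization rests on an extension of the Oxtoby--Ulam theorem from single measures to simplices.
\end{abstract}
\maketitle

\section{Introduction}

The invariant probability measures of a homeomorphism $g$ of a compact metrizable space form a Choquet simplex $K_g$. Furstenberg \cite{Fu} showed that $K_g$ can have more than one point even when $g$ is a minimal analytic diffeomorphism of the torus. Two realization problems arise from this. The abstract one asks which simplices are affinely homeomorphic to $K_g$ for some minimal $g$ of a given kind. The concrete one starts from a set $K$ of measures on a given space, and asks for a minimal $g$ such that $K_g$ is equal to $K$.

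On a Cantor space both problems are solved. Downarowicz \cite{Do} realized every metrizable Choquet simplex. The concrete problem matters there because $K_g$ determines $g$ up to orbit equivalence \cite{GPS}. After partial results of Akin \cite{Ak} and Dahl \cite{Da}, it received the following answer.

\begin{theorem*}[Ibarluc\'ia--Melleray \cite{IM}]
A nonempty compact convex set $K$ of atomless, fully supported probability measures on a Cantor space equals $K_g$ for some minimal homeomorphism $g$ exactly when it is good and approximately divisible.
\end{theorem*}

Goodness is a comparison property of clopen sets due to Glasner and Weiss \cite{GW}, and approximate divisibility asks that clopen sets split into nearly equal parts for all measures in $K$ at once. Melleray \cite{Me} later deduced the second condition from the others. Glasner and Liu \cite{GL} recently proved that minimal Cantor actions of countable amenable groups give no further sets of measures.

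This paper treats the two problems on manifolds. There are no clopen sets to work with, and a minimal homeomorphism cannot be assembled by cutting and stacking. For a single measure, the answer comes from two classical results.

\begin{theorem*}[Oxtoby--Ulam \cite{OU}; see also \cite{AP}]
Any two atomless, fully supported probability measures on a closed connected manifold are images of one another under a homeomorphism.
\end{theorem*}

\begin{theorem*}[Fathi--Herman \cite{FH}]
A closed connected manifold with a smooth circle action without fixed points admits a minimal, uniquely ergodic $C^\infty$ diffeomorphism.
\end{theorem*}

The second theorem is proved with the approximation by conjugation method of Anosov and Katok \cite{AK}. With the same method, Windsor \cite{Wi} built minimal diffeomorphisms having a prescribed number of ergodic measures, and Banerjee and Kunde \cite{BK} gave real-analytic examples on the torus with any finite number of them. Cortez and Rivera-Letelier \cite{CR} realized arbitrary simplices by restricting logistic maps to minimal Cantor sets. We know of no earlier realization of arbitrary simplices by minimal diffeomorphisms, and of no solution to the concrete problem on a manifold beyond the case of one measure.

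From now on $M$ is a closed connected smooth manifold of dimension $n\ge 2$. In the next definition, a \emph{ball} is the image of the closed unit ball under an open topological embedding $\R^n\to M$, and $\|\cdot\|$ is the bounded Lipschitz norm, which metrizes the weak topology on $\Prob(M)$.

\begin{defn*}
A nonempty set $K\subseteq\Prob(M)$ is a \emph{dynamical simplex on $M$} if the following hold.
\begin{itemize}
\item $K$ is compact and convex.
\item Each measure in $K$ is atomless and fully supported.
\item $K$ satisfies the \emph{lattice condition}: the positive part of any linear combination of elements of $K$ is a nonnegative multiple of an element of $K$.
\item $K$ is \emph{approximately divisible}: for every integer $q\ge1$ and every $\eps>0$, there are finitely many disjoint balls of diameter less than $\eps$, colored with the colors $1,\dots,q$, such that the union $B_c$ of the balls of color $c$ satisfies $\|q\,\mu|_{B_c}-\mu\|<\eps$ for all $c$ and all $\mu\in K$.
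\end{itemize}
\end{defn*}

The terminology is adapted from \cite{Da,IM}. The lattice condition, which is obviously necessary, takes the place of goodness. Our main result shows that nothing else is required.

\begin{theorem}\label{t:main}
Assume that $M$ carries a smooth circle action without fixed points. For $K\subseteq\Prob(M)$, the following are equivalent.
\begin{enumerate}
\item $K=K_g$ for some minimal homeomorphism $g$ of $M$.
\item $K$ is a dynamical simplex on $M$.
\item $K=K_g$ for some minimal homeomorphism $g$ which is topologically conjugate to a volume-preserving $C^\infty$ diffeomorphism of $M$.
\end{enumerate}
When $M=\T^2$, the diffeomorphism in (3) can be taken real-analytic.
\end{theorem}

The hypothesis covers tori, odd-dimensional spheres and compact connected Lie groups of dimension at least $2$, as well as the Klein bottle. In particular it covers every closed surface that has a minimal homeomorphism. In finite dimension the criterion is very simple.

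\begin{cor}\label{c:finite}
Let $M$ be as in Theorem \ref{t:main}. Distinct probability measures $\mu_1,\dots,\mu_k$ on $M$ form the list of all ergodic measures of some minimal homeomorphism if and only if they are atomless, fully supported and mutually singular.
\end{cor}

Theorem \ref{t:main} follows from two independent statements. The first one extends the Oxtoby--Ulam theorem and needs no circle action.

\begin{theorem}\label{t:OU}
Let $K$ and $L$ be dynamical simplices on $M$, and let $\theta\colon K\to L$ be an affine homeomorphism. There is a homeomorphism $h$ of $M$ such that $h_*\mu=\theta(\mu)$ for all $\mu\in K$.
\end{theorem}

So on a manifold the concrete problem reduces to the abstract one. This fails on a Cantor space, where the values taken on clopen sets are a further invariant. The second statement solves the abstract problem within the class of diffeomorphisms. In it, $\vol$ is the normalized volume of a Riemannian metric invariant under the circle action.

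\begin{theorem}\label{t:smooth}
Assume that $M$ carries a smooth circle action without fixed points. Let $\Delta$ be a metrizable Choquet simplex and $p_0\in\Delta$. There are a minimal $C^\infty$ diffeomorphism $g$ of $M$ and an affine homeomorphism $\alpha\colon\Delta\to K_g$ such that $\alpha(p_0)=\vol$. On the flat torus $\T^2$, one can take $g$ real-analytic.
\end{theorem}

The usual proof of the Oxtoby--Ulam theorem adjusts the mass of each cell of a subdivision exactly, by means of the intermediate value theorem. That tool is missing when masses are affine functions on a simplex. We work with approximations instead: almost all of the mass is packed into small balls with prescribed affine masses, the balls are moved, and a back-and-forth argument removes the errors. This last step has the form of Elliott's approximate intertwining for $C^*$-algebras.

For Theorem \ref{t:smooth} we use the Baire category version of the Anosov--Katok method, as in \cite{FH}. We apply it to pairs made of a diffeomorphism and an affine family of invariant measures, and this keeps track of the topology of the limiting simplex. Conjugating by shears to obtain analyticity is an idea taken from \cite{BK}.

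\section{Background and notations}

We fix a Riemannian distance $d$ on $M$. A \emph{test function} is a $1$-Lipschitz function with values in $[-1,1]$. For a signed measure $\sigma$, we let $\|\sigma\|$ be the supremum of $|\int f\,d\sigma|$ over all test functions $f$. Lipschitz functions are dense in $C(M)$, so on a set of measures of bounded total variation, each map $\sigma\mapsto\int f\,d\sigma$ with $f\in C(M)$ is uniformly continuous for this norm. It follows that the image of a dynamical simplex under a homeomorphism of $M$ is a dynamical simplex.

The \emph{displacement} of $h\in\Homeo(M)$ is $\sup_x d(hx,x)$. A \emph{cell} is an open subset of $M$ homeomorphic to $\R^n$. A cell or a ball is \emph{smooth} if it is given by a smooth embedding of $\R^n$. Every compact subset of a (smooth) cell lies in a (smooth) ball inside that cell. A \emph{packing} is a finite family of pairwise disjoint balls, and its \emph{mesh} is the largest of their diameters. Recall that $M$ has smooth triangulations of arbitrarily small mesh. The open $n$-simplices of such a triangulation are smooth cells, and the $(n-1)$-skeleton is closed, nowhere dense and of volume zero.

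We write $\Aff(\Delta)$ for the Banach space of continuous affine real functions on a compact convex set $\Delta$. Each continuous functional on $\Aff(\Delta)$ is a linear combination of two evaluations. Two facts about a metrizable Choquet simplex $\Delta$ will be needed.

\begin{itemize}
\item[(S1)] If $\sum_i b_i=\sum_l c_l$ are finite sums of nonnegative elements of $\Aff(\Delta)$, then there are nonnegative $a_{il}\in\Aff(\Delta)$ with $\sum_l a_{il}=b_i$ and $\sum_i a_{il}=c_l$. This is the Riesz decomposition property; see \cite[\S II.3]{Al}.
\item[(S2)] The identity of $\Delta$ is a uniform limit of maps $p\mapsto\sum_{v=1}^k a_v(p)p_v$, where $p_v\in\Delta$, the $a_v\in\Aff(\Delta)$ are strictly positive, and $\sum_v a_v=1$.
\end{itemize}

To get (S2), use the theorem of Lazar and Lindenstrauss \cite{LL} that $\Delta$ is an inverse limit of finite-dimensional simplices with surjective affine bonding maps. Project $\Delta$ onto a late term of the system, let $b_1,\dots,b_k$ be the barycentric coordinates of the projection, and let the $p_v$ lift the vertices. Then $p$ and $\sum b_v(p)p_v$ lie in the same fiber, which is small. Now put $a_v=(1-s)b_v+s/k$ for a small $s>0$.

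If $K$ is compact, convex and satisfies the lattice condition, then its linear span is a sublattice of the space of signed measures, with positive cone $\R_+K$. Hence a dynamical simplex is a Choquet simplex.

The assumption $n\ge2$ enters through the next lemma, which is classical for points (compare \cite{NS}).

\begin{lemma}\label{l:move}
Let $B_1,\dots,B_k$ be a packing of mesh less than $r$, and let $y_1,\dots,y_k$ be points, not necessarily distinct, with $d(y_i,B_i)<r$. For every $\eta>0$ there is a homeomorphism $h$ of displacement less than $3r$ which maps each $B_i$ into the $\eta$-neighborhood of $y_i$. If the balls are smooth, $h$ can be taken to be a diffeomorphism smoothly isotopic to the identity.
\end{lemma}

\begin{proof}
Let $x_i$ be the center of $B_i$. Choose distinct points $y_i'$ with $d(y_i',y_i)<\eta$ and $d(x_i,y_i')<2r$, and join $x_i$ to $y_i'$ by a smooth path $\gamma_i\colon[0,1]\to M$ of speed less than $2r$. The points of $M^k$ with two equal coordinates form a finite union of submanifolds of codimension $n\ge2$. So, after a small perturbation fixing the endpoints, the points $\gamma_i(t)$ are distinct for every $t$. A partition of unity extends the velocities $\gamma_i'(t)$ to a time-dependent vector field of norm less than $2r$. Its time-one map $u$ has displacement less than $2r$ and sends $x_i$ to $y_i'$.

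Enlarge the $B_i$ slightly, keeping them disjoint and of diameter less than $r$. Let $v$ be supported in the enlarged balls and contract each $B_i$ radially into a very small neighborhood of $x_i$. Then $h=uv$ is as required.
\end{proof}

Next comes a general position statement. It is a variant of the arguments used by Shub--Weiss \cite{SW} and Lindenstrauss \cite{Li} to produce sets with small boundaries. We need the sets to be balls, so we move a triangulation by an ambient homeomorphism.

\begin{lemma}\label{l:position}
Let $f_1,\dots,f_N\in\Homeo(M)$ be such that $f_1(x),\dots,f_N(x)$ are distinct for every $x$, and let $F\subseteq M$ be closed and nowhere dense. Let $\mathcal O$ be the set of all $h\in\Homeo(M)$ such that, for every $x$, at most $n$ of the points $f_i(x)$ belong to $h(F)$. Then $\mathcal O$ is open and dense. If the $f_i$ are diffeomorphisms, $\mathcal O$ contains diffeomorphisms of arbitrarily small displacement.
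\end{lemma}

\begin{proof}
Cover $M$ by finitely many compact sets $P$, each contained in a smooth cell $V$ whose images $f_1(V),\dots,f_N(V)$ are disjoint. For such a $P$ and distinct indices $i_0,\dots,i_n$, consider the condition
\begin{equation}\label{e:position}
P\cap f_{i_0}^{-1}(h(F))\cap\dots\cap f_{i_n}^{-1}(h(F))=\emptyset .
\end{equation}
These finitely many conditions define $\mathcal O$, and each of them is open by compactness. It is therefore enough to show that any $h$ can be made to satisfy one given condition \eqref{e:position} by composing it with a homeomorphism of arbitrarily small displacement, smooth if the $f_i$ are.

Identify $V$ with $\R^n$ and fix a small $\delta>0$. For $0\le k\le n$, consider the grid of cubes of side $\delta$ translated by $\frac{k\delta}{n+1}(1,\dots,1)$, and let $\mathcal Q_k$ be the set of its open cubes that meet $P$. Each coordinate of a point lies on a hyperplane of at most one of these $n+1$ grids, so the cubes of $\mathcal Q_0,\dots,\mathcal Q_n$ cover $P$. Choose compact sets $C_Q\subseteq Q$ which still cover $P$.

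The cells $f_{i_k}(Q)$, for $0\le k\le n$ and $Q\in\mathcal Q_k$, are pairwise disjoint, and their diameters tend to $0$ with $\delta$. None of them is contained in $h(F)$. Inside a cell, a compact set can be moved into any nonempty open set by a compactly supported homeomorphism, which can be chosen smooth in a smooth cell. So there is a homeomorphism $w$, supported in these cells, which moves every $f_{i_k}(C_Q)$ off $h(F)$. Then $w^{-1}h$ satisfies \eqref{e:position}.
\end{proof}

\begin{cor}\label{c:packing}
Let $f_1,\dots,f_N$ be diffeomorphisms such that $f_1(x),\dots,f_N(x)$ are distinct for every $x$. There are packings of smooth balls, of arbitrarily small mesh, whose union has mass at least $1-n/N$ for every probability measure invariant under all the $f_i$.
\end{cor}

\begin{proof}
Apply Lemma \ref{l:position} to the $(n-1)$-skeleton $F$ of a fine triangulation, and take a diffeomorphism $h\in\mathcal O$ of small displacement. By compactness, $h(F)$ has an open neighborhood $W$ which contains at most $n$ of the points $f_i(x)$, for every $x$. Integrating in $x$ shows that $W$ has mass at most $n/N$ for every invariant measure. The compact set $M\setminus W$ lies in the union of the disjoint smooth cells that make up $M\setminus h(F)$, so it is covered by one smooth ball in each of them.
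\end{proof}

We now give the two basic families of dynamical simplices. The first one shows that approximate divisibility is automatic in finite dimension, as it is on a Cantor space \cite{Da,IM}.

\begin{prop}\label{p:finite}
The convex hull $K$ of finitely many mutually singular, atomless, fully supported probability measures $\mu_1,\dots,\mu_k$ is a dynamical simplex.
\end{prop}

\begin{proof}
The positive part of $\sum t_i\mu_i$ is $\sum t_i^+\mu_i$, so only approximate divisibility needs an argument. By the classical Oxtoby--Ulam theorem we may assume that the average of the $\mu_i$ is the normalized Riemannian volume. Fine triangulations then provide packings of arbitrarily small mesh whose union has mass arbitrarily close to $1$ for each $\mu_i$. The masses of the individual balls tend to $0$ with the mesh.

Color the balls independently and uniformly at random with $q$ colors. For a test function $f$, the random variable $q\int_{B_c}f\,d\mu_i$ has mean $\int_{\bigcup B}f\,d\mu_i$ and variance at most $q\max_B\mu_i(B)$. The set of test functions is compact in $C(M)$. Chebyshev's inequality, applied to a finite net of test functions, gives a coloring which works for each $\mu_i$, and hence for every element of $K$.
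\end{proof}

\begin{prop}\label{p:necessary}
If $g$ is a minimal homeomorphism of $M$, then $K_g$ is a dynamical simplex.
\end{prop}

\begin{proof}
The set $K_g$ is nonempty, compact and convex. Its elements are atomless and fully supported by minimality. The positive part of an invariant signed measure is invariant, which gives the lattice condition. We turn to approximate divisibility.

Call a \emph{tiling} a finite family of disjoint cells whose union has full measure for every $\mu\in K_g$. There are tilings of arbitrarily small mesh. Indeed, let $F$ be the $(n-1)$-skeleton of a fine triangulation, and apply Lemma \ref{l:position} to $g,g^2,\dots,g^N$ for every $N$. The Baire category theorem gives $h$ close to the identity such that each $g$-orbit meets $h(F)$ at most $n$ times. Then $h(F)$ is null for all invariant measures, and the components of its complement form a tiling.

Fix $q$, a small $\eta>0$, and a tiling $\mathcal P$ of mesh less than $\eta$. Let $N>q|\mathcal P|/\eta$, and let $W$ be a cell of another tiling, so small that $W,gW,\dots,g^{N-1}W$ are disjoint. For a sequence $s=(P_0,\dots,P_{r-1})$ in $\mathcal P$, let $W_s$ be the open set of all $x\in W$ such that
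\[
g^rx\in W,\qquad g^ix\notin\overline W\ \text{ for } 0<i<r,\qquad g^ix\in P_i\ \text{ for }0\le i<r .
\]
Return times to $W$ are bounded, so only finitely many $W_s$ are nonempty. The \emph{levels} $g^iW_s$, for $0\le i<r$, are disjoint open sets. They cover every point whose orbit stays in $\bigcup\mathcal P$ and avoids $\partial W$, so their union $A$ has full measure for all $\mu\in K_g$.

For each $s$ and each $P\in\mathcal P$, color the levels $g^iW_s$ with $P_i=P$ cyclically with $q$ colors. Let $A_c$ be the union of all levels of color $c$. For $\mu\in K_g$ and $P\in\mathcal P$ we have
\[
\Bigl|\mu(A_c\cap P)-\frac{\mu(P)}q\Bigr|\le\sum_s\mu(W_s)\le\frac1N .
\]
A test function varies by less than $\eta$ on each $P$. Therefore $\|q\,\mu|_{A_c}-\mu\|\le\eta(2+\eta)+\eta$.

It remains to replace the sets $A_c$ by unions of balls. By Dini's theorem on $K_g$, an open set of full measure for all $\mu\in K_g$ contains a compact set of measure greater than $1-\eta$ for all $\mu\in K_g$. Choose such a compact set $C\subseteq A$. Take a tiling of mesh less than $\eta$, so fine that its cells which meet $C$ are contained in $A$, and choose such a compact set $C'$ in the union of this tiling. A cell $E$ which meets $C$ is connected, so it lies in a single $A_c$. Choose a ball in $E$ containing $E\cap C'$, and give it the color $c$. The resulting packing has mass greater than $1-2\eta$ for all $\mu\in K_g$, and $B_c\subseteq A_c$. Thus $\|q\,\mu|_{B_c}-q\,\mu|_{A_c}\|\le2q\eta$. Since $\eta$ was arbitrary, this concludes the proof.
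\end{proof}

\section{Affinely homeomorphic dynamical simplices are conjugate}

In this section $K$ is a dynamical simplex on $M$. For $f\in C(M)$, we define $\hat f\in\Aff(K)$ by $\hat f(\mu)=\int f\,d\mu$. Our first goal is to realize decompositions in $\Aff(K)$ by packings. The lattice condition realizes them by functions.

\begin{lemma}\label{l:functions}
Let $f\in C(M)$ be nonnegative, and let $a_1,\dots,a_m\in\Aff(K)$ be nonnegative with $\sum a_j=\hat f$. For every $\eta>0$ there are nonnegative $f_1,\dots,f_m\in C(M)$ such that $\sum f_j=f$ and $|\hat f_j-a_j|<\eta$ on $K$.
\end{lemma}

\begin{proof}
Let $E$ be the linear span of $K$. Each $a\in\Aff(K)$ extends to a linear form $\sigma\mapsto\langle\sigma,a\rangle$ on $E$, and every continuous functional on $\Aff(K)$ is given by some $\sigma\in E$. The tuples $(\hat f_1,\dots,\hat f_m)$ with $f_j\ge0$ and $\sum f_j=f$ form a convex subset of $\Aff(K)^m$. If $(a_1,\dots,a_m)$ is not in its closure, the Hahn--Banach theorem gives $\sigma_1,\dots,\sigma_m\in E$ such that
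\[
\sum_j\langle\sigma_j,a_j\rangle>\sup\Bigl\{\sum_j\int f_j\,d\sigma_j \colon f_j\ge0,\ \sum_j f_j=f\Bigr\}.
\]
By the Riesz--Kantorovich formula, the supremum equals $\int f\,d\tau$, where $\tau$ is the least upper bound of the $\sigma_j$ in the lattice of signed measures. The lattice condition gives $\tau\in E$ and $\tau-\sigma_j\in\R_+K$. Hence
\[
\sum_j\langle\sigma_j,a_j\rangle\le\sum_j\langle\tau,a_j\rangle=\int f\,d\tau ,
\]
a contradiction.
\end{proof}

Approximate divisibility then turns functions into packings.

\begin{lemma}\label{l:balls}
Let $f_1,\dots,f_m$ be a continuous partition of unity on $M$, and let $\eta>0$. There is a packing of mesh less than $\eta$, whose balls are labeled by $1,\dots,m$, with the following properties: each ball labeled $e$ meets $\{f_e>0\}$, and the union $D_e$ of the balls labeled $e$ satisfies $|\mu(D_e)-\hat f_e(\mu)|<\eta$ for all $\mu\in K$.
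\end{lemma}

\begin{proof}
Fix $q>2/\eta$, and take a packing with $q$ colors as in the definition of approximate divisibility, for a small $\eps$. Below, $o(1)$ denotes quantities tending to $0$ with $\eps$, uniformly in $\mu\in K$. Put $F_e=f_1+\dots+f_e$ and $F_0=0$. Choose a point $x_B$ in each ball $B$. If $B$ has color $c$, label it by the unique $e$ such that
\[
qF_{e-1}(x_B)<c\le qF_e(x_B).
\]
Then $f_e(x_B)>0$. Let $G_e=D_1\cup\dots\cup D_e$, so that a ball of color $c$ lies in $G_e$ exactly when $c\le qF_e(x_B)$.

Let $\chi(t)=\min(1,\max(0,t))$. For $t\in[0,q]$, the indicator of the event $c\le t$ lies between $\chi(t-c)$ and $\chi(t-c+1)$. Moreover,
\[
\sum_{c=1}^q\chi(t-c+1)=t,\qquad\sum_{c=1}^q\chi(t-c)\ge t-1 .
\]
The functions $\chi(qF_e-c+1)$ are continuous and do not depend on $\eps$. Therefore
\[
\mu(G_e)\le\sum_{c=1}^q\int_{B_c}\chi(qF_e-c+1)\,d\mu+o(1)=\int F_e\,d\mu+o(1).
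\]
In the same way, $\mu(G_e)\ge\int F_e\,d\mu-1/q-o(1)$. Subtracting the estimates for $e$ and $e-1$ gives $|\mu(D_e)-\hat f_e(\mu)|\le1/q+o(1)$.
\end{proof}

The next proposition is the main step. It says that a small affine perturbation of $K$ is induced, up to an arbitrarily small error, by a small homeomorphism.

\begin{prop}\label{p:local}
For every $\eps>0$ there is $\delta>0$ with the following property. Let $\beta\colon K\to\Prob(M)$ be continuous and affine, with $\sup_K\|\beta(\mu)-\mu\|<\delta$. Then, for every $\eta>0$, there is a homeomorphism $h$ of displacement less than $\eps$ such that $\sup_K\|h_*\mu-\beta(\mu)\|<\eta$.

If $\eps>6\diam M$, the conclusion holds for every continuous affine $\beta$.
\end{prop}

\begin{proof}
Fix a partition of unity $f_1,\dots,f_k$ by nonzero functions whose supports have diameter less than $\eps/6$. Join two indices when the corresponding supports meet. This graph is connected because $M$ is, and we fix a rooted spanning tree in it. By compactness and full support, there is $\kappa>0$ such that $\hat f_i\ge2k^2\kappa$ on $K$ for all $i$.

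For $f\in C(M)$, define $\tilde f\in\Aff(K)$ by $\tilde f(\mu)=\int f\,d\beta(\mu)$. Choose $\delta$ so that the assumption on $\beta$ forces $|\hat f_i-\tilde f_i|\le\kappa$ for all $i$. If $\eps>6\diam M$, we can take $k=1$ and $f_1=1$, and no assumption is needed.

We first transport $(\hat f_i)$ to $(\tilde f_i)$ along the tree. For a vertex $i$ with parent $i^+$, let $\varphi_i$ be the sum of $\hat f_j-\tilde f_j$ over $i$ and all its descendants. Then $|\varphi_i|\le k\kappa$. Define
\[
t_{i\,i^+}=k\kappa+\varphi_i,\qquad t_{i^+i}=k\kappa,
\]
and, for every vertex $i$, let $t_{ii}=\hat f_i-\sum_j t_{ij}$, the sum running over the neighbors of $i$ in the tree. Call $(i,j)$ \emph{allowed} when $i$ and $j$ are equal or are neighbors. For allowed pairs, the $t_{ij}$ are nonnegative elements of $\Aff(K)$, and
\[
\sum_j t_{ij}=\hat f_i,\qquad\sum_i t_{ij}=\tilde f_j .
\]

Now fix a small $\eta>0$, and a partition of unity $(u_l)$ whose supports have diameter less than $\eta$. Whenever $f_ju_l\neq0$, choose a point $y_{jl}$ at which this function is positive. Apply (S1), for each $j$, to the equality $\sum_i t_{ij}=\sum_l\widetilde{f_ju_l}$. We obtain nonnegative $a_{ijl}\in\Aff(K)$, indexed by the set $\Lambda$ of triples with $(i,j)$ allowed and $f_ju_l\ne0$, such that
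\[
\sum_{j,l}a_{ijl}=\hat f_i,\qquad\sum_i a_{ijl}=\widetilde{f_ju_l}.
\]

Apply Lemma \ref{l:functions} to each $f_i$, and then Lemma \ref{l:balls} to the resulting partition of unity. This gives a packing of mesh less than $\eps/3$, labeled by $\Lambda$, in which each ball labeled $(i,j,l)$ meets the support of $f_i$, and
\[
|\mu(D_{ijl})-a_{ijl}(\mu)|<\eta/|\Lambda|\qquad\text{for all }\mu\in K .
\]
In particular, the packing has mass greater than $1-\eta$ for all $\mu\in K$. A ball labeled $(i,j,l)$ is at distance less than $\eps/3$ from $y_{jl}$. By Lemma \ref{l:move}, some $h$ of displacement less than $\eps$ maps each $D_{ijl}$ into the $\eta$-neighborhood of $y_{jl}$.

Let $f$ be a test function and $\mu\in K$. Then $\int f\,dh_*\mu$ is within $2\eta$ of $\sum_\Lambda f(y_{jl})\mu(D_{ijl})$. This sum is within $\eta$ of
\[
\sum_\Lambda f(y_{jl})\,a_{ijl}(\mu)=\sum_{j,l}f(y_{jl})\int f_ju_l\,d\beta(\mu),
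\]
which in turn is within $\eta$ of $\int f\,d\beta(\mu)$. So $\|h_*\mu-\beta(\mu)\|\le4\eta$, and $\eta$ was arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:OU}]
Fix a complete metric $\rho$ inducing the uniform topology on $\Homeo(M)$. For $u,v\in\Homeo(M)$, put
\[
D(u,v)=\sup_{\mu\in K}\|u_*\mu-v_*\theta(\mu)\| .
\]
Given $u$ and an integer $m$, we have $\rho(hu,u)<2^{-m}$ whenever $h$ has small enough displacement. Apply Proposition \ref{p:local} to the dynamical simplex $u_*K$ and to maps of the form $u_*\mu\mapsto v_*\theta(\mu)$. We get $\delta(u,m)\in(0,2^{-m})$ such that, for all $v$,
\[
D(u,v)<\delta(u,m)\ \Longrightarrow\ \inf\{D(u',v)\colon\rho(u',u)<2^{-m}\}=0 .
\]
Exchanging the roles of $K$ and $L$, we get $\delta'(v,m)\in(0,2^{-m})$ such that, for all $u$,
\[
D(u,v)<\delta'(v,m)\ \Longrightarrow\ \inf\{D(u,v')\colon\rho(v',v)<2^{-m}\}=0 .
\]

Let $u_0$ be the identity. The last sentence of Proposition \ref{p:local}, applied to $L$ and $\theta^{-1}$, gives $v_0$ with $D(u_0,v_0)<\delta(u_0,0)$. Suppose that $D(u_m,v_m)<\delta(u_m,m)$. Choose $u_{m+1}$ within $2^{-m}$ of $u_m$ such that $D(u_{m+1},v_m)<\delta'(v_m,m)$. Then choose $v_{m+1}$ within $2^{-m}$ of $v_m$ such that $D(u_{m+1},v_{m+1})<\delta(u_{m+1},m+1)$.

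The two sequences converge to homeomorphisms $u$ and $v$, and $D(u,v)=0$. So $h=v^{-1}u$ satisfies $h_*\mu=\theta(\mu)$ for all $\mu\in K$.
\end{proof}

\section{Construction of a minimal diffeomorphism}

We now fix a smooth action $(S_t)_{t\in\R/\Z}$ on $M$ without fixed points, and assume that the Riemannian metric is $S$-invariant. We treat two cases together.
\begin{itemize}
\item In the \emph{smooth case}, $\mathcal G$ is the group of $C^\infty$ diffeomorphisms of $M$ preserving $\vol$, with the $C^\infty$ topology.
\item In the \emph{analytic case}, $M$ is the flat torus $(\R/\Z)^2$ and $S_t(x,y)=(x+t,y)$. Here $\mathcal G$ is the group of biholomorphisms of $(\mathbb C/\Z)^2$ which preserve $M$ and its area, with the topology of locally uniform convergence of maps and their inverses.
\end{itemize}
In both cases $\mathcal G$ is a Polish group which embeds continuously in $\Homeo(M)$, and $t\mapsto S_t$ is a continuous map into $\mathcal G$.

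The vector field generating $S$ does not vanish, so the stabilizers of points are finite and of bounded order. Call an integer $q\ge1$ \emph{admissible} if it is coprime to all these orders. Call a rational number admissible if its denominator is. Admissible integers are closed under products and include all large primes, so admissible rationals are dense. If $q$ is admissible, the cyclic group generated by $S_{1/q}$ acts freely, and the quotient $M_q$ is a closed connected Riemannian manifold. We use the same letter for a measure on $M$ and for its image on such a quotient.

We need a volume-preserving version of Lemma \ref{l:move}. It relies on the following form of Moser's theorem \cite{Mo}: if two smooth positive densities on a connected manifold differ by a compactly supported density of integral zero, then one is the image of the other under a diffeomorphism which is isotopic to the identity with compact support.

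\begin{lemma}\label{l:moser}
Let $q$ be admissible, and let $V_1,\dots,V_J$ be disjoint cells in $M_q$. Consider a packing of smooth balls in $M_q$, each of which is assigned to one of the $V_c$. Suppose that, for each $c$, the total volume of the balls assigned to $V_c$ is less than $\vol(V_c)$. Then there is $h\in\mathcal G$, commuting with $S_{1/q}$, such that the induced map $\bar h$ of $M_q$ sends each ball into the cell assigned to it.
\end{lemma}

\begin{proof}
Lemma \ref{l:move} gives a diffeomorphism $u$ of $M_q$, isotopic to the identity, which sends each ball into its cell. Let $Z$ be the union of the images of the balls, and let $\omega=u_*\vol$. Then $\omega(Z\cap V_c)<\vol(V_c)$ for each $c$. So we can choose a smooth positive density $\omega'$ which equals $\omega$ near $Z$, equals $\vol$ outside a compact subset of $\bigcup V_c$, and satisfies $\omega'(V_c)=\vol(V_c)$ for all $c$.

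The manifold $M_q\setminus Z$ is connected, since $n\ge2$. Moser's theorem gives a diffeomorphism $v$, supported in $M_q\setminus Z$, with $v_*\omega=\omega'$. Applied in each $V_c$, it gives a diffeomorphism $w$ preserving each $V_c$, with $w_*\omega'=\vol$. Then $\bar h=wvu$ preserves volume, is isotopic to the identity, and sends each ball into its cell. Lifting the isotopy to $M$ gives a lift $h$ of $\bar h$ which commutes with the deck transformation $S_{1/q}$. This settles the smooth case.

In the analytic case, $M_q$ is a flat torus. Call a \emph{shear} a map $(x,y)\mapsto(x+\varphi(y),y)$ or $(x,y)\mapsto(x,y+\psi(x))$, where $\varphi$ and $\psi$ are real trigonometric polynomials with the periods of $M_q$. Every smooth area-preserving diffeomorphism of $M_q$ isotopic to the identity is a uniform limit of compositions of shears. Indeed, such a map is Hamiltonian up to a translation, and for Hamiltonian maps this is the approximation theorem of \cite{BT}. (It follows from the Lie--Trotter formulas, because the trigonometric polynomials in $x$ alone and in $y$ alone generate all trigonometric polynomials under sums and Poisson brackets.) Sending finitely many compact sets into given open sets is an open condition, so we may replace $\bar h$ by a composition of shears. Each shear lifts to an element of $\mathcal G$ commuting with $S_{1/q}$.
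\end{proof}

The next proposition provides the conjugating maps. It controls the image of every $S$-invariant measure, which is what will rule out unwanted invariant measures in the limit.

\begin{prop}\label{p:conjugacy}
Let $q$ be admissible and $\eps>0$. There is $\delta>0$ with the following property. Let $\rho_1,\dots,\rho_k$ be $S_{1/q}$-invariant probability measures, and let $w_1,\dots,w_k>0$ satisfy $\sum w_v=1$ and $\|\sum w_v\rho_v-\vol\|<\delta$. Then there are $h\in\mathcal G$ commuting with $S_{1/q}$, and mutually singular $S$-invariant probability measures $\lambda_1,\dots,\lambda_k$, such that:
\begin{enumerate}
\item $\sum w_v\lambda_v=\vol$;
\item $\|h_*\lambda_v-\rho_v\|<\eps$ for all $v$;
\item for every $S$-invariant probability measure $\lambda$, the measure $h_*\lambda$ is at distance less than $\eps$ from the convex hull of $\rho_1,\dots,\rho_k$.
\end{enumerate}
\end{prop}

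\begin{proof}
We may assume $\eps<1$, and we put $\eta=\eps/15$. Let $V_1,\dots,V_J$ be the open $n$-simplices of a smooth triangulation of $M_q$ of mesh less than $\eta$. Extend them to a Borel partition $(V_c^+)$ of $M_q$ with $V_c\subseteq V_c^+\subseteq\overline{V_c}$. These sets have boundaries of volume zero. So we can choose $\delta$, depending only on $q$ and $\eps$, such that the assumption on the $\rho_v$ implies
\begin{equation}\label{e:room}
\sum_v w_v\,\rho_v(V_c^+)\le(1+\eta)\vol(V_c)\qquad\text{for all }c .
\end{equation}

The distance to a fixed $S$-orbit is an $S$-invariant Lipschitz function whose gradient has norm $1$ almost everywhere. Its level sets therefore have volume zero. Cutting along suitable level sets, we partition $M$ into $S$-invariant Borel sets $U_v$ with $\vol(U_v)=w_v$ and $\vol(\partial U_v)=0$. Let $\lambda_v=\vol|_{U_v}/w_v$. These measures are mutually singular and satisfy (1).

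Choose admissible integers $\ell>J/\eta$ and $N>n/\eta$. The maps of $M_{q\ell}$ induced by $S_{i/(Nq\ell)}$, for $0\le i<N$, take distinct values at each point, because $Nq\ell$ is admissible. By Corollary \ref{c:packing}, $M_{q\ell}$ has a packing of smooth balls, of mesh as small as we like, whose union has mass at least $1-\eta$ for every $S$-invariant probability measure.

We view the $U_v$ as subsets of $M_{q\ell}$, and give a ball the \emph{type} $v$ if its center lies in $U_v$. We take the mesh so small that the balls meeting $\bigcup\partial U_v$ have total volume less than $\eta\min_v w_v$. Every other ball is contained in a single $U_v$. Thus the balls of type $v$ have total volume at most $(1+\eta)w_v$, and total $\lambda_v$-mass at least $1-2\eta$.

Each ball $B$ of the packing has $\ell$ disjoint lifts $B^1,\dots,B^\ell$ to $M_q$. The circle action permutes them transitively, so they have the same mass for every $S$-invariant measure. For each $v$, choose disjoint subsets $I_{v,1},\dots,I_{v,J}$ of $\{1,\dots,\ell\}$ with
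\[
|I_{v,c}|=\lfloor(1-3\eta)\,\ell\,\rho_v(V_c^+)\rfloor .
\]
If $B$ has type $v$ and $i\in I_{v,c}$, assign $B^i$ to $V_c$. Discard the lifts which are left unassigned. By \eqref{e:room}, the volume assigned to $V_c$ is at most
\[
\sum_v(1+\eta)w_v(1-3\eta)\rho_v(V_c^+)\le(1-3\eta)(1+\eta)^2\vol(V_c)<\vol(V_c).
\]
Let $h$ be given by Lemma \ref{l:moser}.

Let $\lambda$ be an $S$-invariant probability measure, and let $t_v$ be the $\lambda$-mass in $M_{q\ell}$ of the balls of type $v$. Then $1-\eta\le\sum t_v\le1$. Put $\rho=\sum t_v\rho_v$. The lifts assigned to $V_c$ have total $\lambda$-mass
\[
s_c=\sum_v t_v|I_{v,c}|/\ell .
\]
So both $\bar h_*\lambda$ and $\rho$ give mass at least $s_c$ to $V_c^+$. Moreover,
\[
\sum_c s_c\ge\sum_v t_v-3\eta-J/\ell\ge\sum_v t_v-4\eta\ge1-5\eta .
\]
Hence, for every test function $\bar f$ on $M_q$, the integrals of $\bar f$ against $\bar h_*\lambda$ and $\rho$ differ by at most $\eta+5\eta+4\eta$. On $M$, the measures $h_*\lambda$ and $\rho$ are $S_{1/q}$-invariant, and averaging a test function over the powers of $S_{1/q}$ gives a test function on $M_q$. We conclude that $\|h_*\lambda-\rho\|\le10\eta$.

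Since $\rho$ is within $\eta$ of the convex hull of the $\rho_v$, this proves (3). For $\lambda=\lambda_v$ we have $t_v\ge1-2\eta$, so $\|\rho-\rho_v\|\le4\eta$, and (2) follows.
\end{proof}

Fix a metrizable Choquet simplex $\Delta$ and a point $p_0\in\Delta$. Let $\mathcal Z$ be the set of continuous affine maps $\alpha\colon\Delta\to\Prob(M)$ with $\alpha(p_0)=\vol$. It is complete for the uniform distance. Let $\mathcal A_0\subseteq\mathcal G\times\mathcal Z$ consist of all pairs $(g,\alpha)$ such that $\alpha(\Delta)\subseteq K_g$ and $g=HS_rH^{-1}$ for some $H\in\mathcal G$ and some admissible rational $r$. Let $\mathcal A$ be the closure of $\mathcal A_0$. It is completely metrizable, and it is nonempty because $\alpha$ may be constant. Every $(g,\alpha)\in\mathcal A$ satisfies $\alpha(\Delta)\subseteq K_g$.

\begin{prop}\label{p:generic}
Let $\eps>0$, let $a\in\Aff(\Delta)$, and let $\varphi\in C(M)$ be nonnegative and nonzero. The pairs $(g,\alpha)$ satisfying the following three conditions form a dense open subset of $\mathcal A$.
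\begin{enumerate}
\item $\dist(\mu,\alpha(\Delta))<\eps$ for all $\mu\in K_g$.
\item There is $f\in C(M)$ such that $|\int f\,d\alpha(p)-a(p)|<\eps$ for all $p\in\Delta$.
\item $\int\varphi\,d\alpha(p)>0$ for all $p\in\Delta$.
\end{enumerate}
\end{prop}

\begin{proof}
The last two conditions are open because $\Delta$ is compact. The first one is open because, when $g_m\to g$, every limit point of a sequence $\mu_m\in K_{g_m}$ belongs to $K_g$.

For density, it is enough to approximate elements of $\mathcal A_0$. Each $H\in\mathcal G$ acts on $\mathcal A$ by the homeomorphism $(g,\alpha)\mapsto(HgH^{-1},H_*\alpha)$, and $H_*$ is uniformly continuous on $\Prob(M)$. Since $\eps$ and $\varphi$ are arbitrary, it is thus enough to approximate pairs $(S_r,\alpha)\in\mathcal A_0$. Let $q$ be the denominator of $r$, so that all the measures $\alpha(p)$ are $S_{1/q}$-invariant.

Let $0<\eta<\eps/3$, and let $\delta<\eta$ be given by Proposition \ref{p:conjugacy} for $q$ and $\eta$. By (S2), there are $p_1,\dots,p_k\in\Delta$ and strictly positive $a_1,\dots,a_k\in\Aff(\Delta)$, with sum $1$, such that for all $p\in\Delta$
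\[
\Bigl\|\alpha(p)-\sum_v a_v(p)\alpha(p_v)\Bigr\|<\delta,\qquad\Bigl|a(p)-\sum_v a_v(p)a(p_v)\Bigr|<\eta .
\]
Taking $p=p_0$ shows that Proposition \ref{p:conjugacy} applies to $\rho_v=\alpha(p_v)$ and $w_v=a_v(p_0)$. Let $h$ and $\lambda_1,\dots,\lambda_k$ be as in its conclusion, and define
\[
\alpha'(p)=\sum_v a_v(p)\,h_*\lambda_v,\qquad g'=hS_{r'}h^{-1},
\]
where $r'\neq r$ is an admissible rational close to $r$.

We have $\alpha'(p_0)=h_*\vol=\vol$, and each $\alpha'(p)$ is $g'$-invariant. So $(g',\alpha')\in\mathcal A_0$. The map $\alpha'$ is within $2\eta$ of $\alpha$. As $r'\to r$, the map $g'$ tends in $\mathcal G$ to $hS_rh^{-1}=S_r$. It remains to check the three conditions.

As $r'\to r$, the denominator of $r'$ tends to infinity, so every limit point of $S_{r'}$-invariant probability measures is $S$-invariant. By Proposition \ref{p:conjugacy}(3) and compactness, if $r'$ is close enough to $r$, then every element of $K_{g'}=h_*K_{S_{r'}}$ is at distance less than $\eta$ from $\alpha(\Delta)$. It is then at distance less than $3\eta$ from $\alpha'(\Delta)$, which gives (1).

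The measures $h_*\lambda_v$ are mutually singular. Hence there is $f\in C(M)$ with $|\int f\,dh_*\lambda_v-a(p_v)|<\eta$ for all $v$. Then $|\int f\,d\alpha'(p)-a(p)|<2\eta$ for all $p$, which gives (2).

Finally, the $a_v$ are strictly positive and $\sum w_vh_*\lambda_v=\vol$. So each $\alpha'(p)$ dominates a positive multiple of $\vol$, which gives (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:smooth}]
Let $\eps$ range over the positive rationals and $a$ over a countable dense subset of $\Aff(\Delta)$. Let $\varphi$ range over a countable family of nonnegative nonzero functions such that every nonempty open set contains the support of one of them. By the Baire category theorem, some $(g,\alpha)\in\mathcal A$ satisfies all the corresponding conditions of Proposition \ref{p:generic}.

By (1), $K_g=\alpha(\Delta)$. By (2), $\alpha$ is injective, since the functions $a$ separate the points of $\Delta$. So $\alpha$ is an affine homeomorphism from $\Delta$ onto $K_g$, and $\alpha(p_0)=\vol$. By (3), every $g$-invariant probability measure has full support. Every nonempty closed invariant set carries such a measure, so $g$ is minimal. Lastly, $g\in\mathcal G$, so $g$ is smooth, and it is real-analytic in the analytic case.
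\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Clearly (3) implies (1), and (1) implies (2) by Proposition \ref{p:necessary}. Assume (2). Then $K$ is a metrizable Choquet simplex. Theorem \ref{t:smooth} gives a minimal volume-preserving diffeomorphism $g_0$, real-analytic if $M=\T^2$, such that $K_{g_0}$ is affinely homeomorphic to $K$. By Proposition \ref{p:necessary}, $K_{g_0}$ is a dynamical simplex. So Theorem \ref{t:OU} gives a homeomorphism $h$ with $h_*K_{g_0}=K$, and $g=hg_0h^{-1}$ is as in (3).
\end{proof}

Corollary \ref{c:finite} now follows from Proposition \ref{p:finite} and the fact that distinct ergodic measures are mutually singular.

\begin{remark}
Proposition \ref{p:necessary} and Theorem \ref{t:OU} hold on every closed connected manifold of dimension at least $2$. On any such manifold, if two minimal homeomorphisms have affinely homeomorphic simplices, then one of them has a conjugate with exactly the same invariant measures as the other. The classification of the homeomorphisms themselves is a much harder matter: Peng \cite{Pe} showed that minimal homeomorphisms of the torus cannot be classified up to conjugacy by countable structures.
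\end{remark}

Two questions are left open. First, we have not decided whether approximate divisibility follows from the other three conditions when $K$ is infinite-dimensional. The argument of \cite{Me} relies on goodness, which has no counterpart here. Second, the circle action was used only to solve the abstract problem. It would be natural to ask whether every closed manifold of dimension at least $2$ that has a minimal homeomorphism has one for each metrizable Choquet simplex. By the remark above, a positive answer would extend the equivalence of (1) and (2) in Theorem \ref{t:main} to all these manifolds.

\end{document}
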